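\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate,xcolor}
\usepackage{fullpage}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\definecolor{termcolor}{rgb}{0.6,0,0.1}
\newcommand{\newword}[1]{\textcolor{termcolor}{\textbf{\emph{#1}}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\QSym}{QSym}
\DeclareMathOperator{\Spec}{Spec}
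\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{James reduced products and product formulas of polylogarithmic length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A product formula approximates the exponential of a sum of operators by a product of exponentials of the summands. Such formulas are basic tools in quantum simulation and numerical integration. However, the length of the known ones grows faster than every power of $\log(1/\eps)$ as the error $\eps$ tends to zero, and polylogarithmic cost has so far required methods that leave the class of products.

We show that product formulas themselves achieve polylogarithmic cost. For $m$ skew-adjoint operators with norms summing to at most $1$, and for any fixed $\delta>0$, we approximate the evolution for time $\tau$ by $O(m(\tau+L)L^{1+\delta})$ exponentials, where $L=\log((\tau+3)/\eps)$. The coefficients are real and do not depend on the operators. A formula can be described as a point of a James reduced product, whose regular functions were identified by Pechenik and Satriano with generalized quasisymmetric functions.

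We also construct real product formulas of order $k$ with at most $mk^{3+\log_2k}$ exponentials, improving on the exponentially long formulas of Suzuki and Yoshida.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For bounded operators $A_1,\dots,A_m$ with sum $A$, a \newword{product formula} of \newword{length} $N$ is an expression
\begin{equation}\label{eq:product-formula}
e^{t_1A_{i_1}}e^{t_2A_{i_2}}\cdots e^{t_NA_{i_N}},
\end{equation}
where the real numbers $t_j$ and the indices $i_j$ are chosen independently of the operators. Its purpose is to approximate $e^{\tau A}$ when only the individual flows $e^{tA_i}$ are available. The first example is the Lie--Trotter formula, a power of
\[
S_1(z)\coloneqq e^{zA_1}\cdots e^{zA_m}.
\]
When the $A_i$ are skew-adjoint, \eqref{eq:product-formula} is a quantum circuit, and its length is the number of gates; this is the original simulation algorithm of S.~Lloyd \cite{Lloyd}. For a survey of product formulas, see \cite{BCM}.

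In this paper, we show that the length need only be polylogarithmic in the accuracy.

\begin{theorem}\label{thm:main}
For every $\delta>0$, there is a constant $C_\delta$ with the following property. Let $m\geq1$, $\tau>0$ and $0<\eps<1$, and put $L=\log((\tau+3)/\eps)$. Then there is a product formula of length
\[
N\leq C_\delta\, m\,(\tau+L)\,L^{1+\delta}
\]
such that
\[
\bigl\|e^{t_1A_{i_1}}\cdots e^{t_NA_{i_N}}-e^{\tau A}\bigr\|\leq\eps
\]
for all skew-adjoint operators $A_1,\dots,A_m$ on a Hilbert space with $\sum_i\|A_i\|\leq1$.
\end{theorem}

A more precise form of Theorem~\ref{thm:main} is given in Section~\ref{sec:polylog}, where the $t_j$ are written in terms of elementary functions and the coefficients of one formula of fixed order. For $\tau=1$, we obtain length $O(mL^2\log L)$, and we do so for elements of an arbitrary Banach algebra (see Corollary~\ref{cor:banach}). No formula can have length $o(L/\log L)$ (see Example~\ref{ex:lower}).

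The earlier bounds come from formulas of high order. We say that \eqref{eq:product-formula} has \newword{order} $k$ if $\prod_je^{zt_jA_{i_j}}=e^{zA}+O(z^{k+1})$ identically in the $A_i$. H.~Yoshida \cite{Yoshida} and M.~Suzuki \cite{Suzuki90,Suzuki91} reached order $2k$ with $3^{k-1}$ and $5^{k-1}$ copies of a second-order formula, respectively. Letting $k$ depend on the error, as in Berry--Ahokas--Cleve--Sanders \cite{BACS}, gives length $m\tau\exp(O(\sqrt L))$ for $\tau\geq1$. Later work has sharpened the dependence on the operators \cite{CSTWZ}, but to our knowledge the factor $\exp(O(\sqrt L))$ has not been improved for general product formulas.

Polylogarithmic dependence on $1/\eps$ was first obtained by Berry--Childs--Cleve--Kothari--Somma \cite{BCCKS14,BCCKS15}, and the optimal query complexity by G.~H.~Low--I.~Chuang \cite{LowChuang}. Those algorithms use ancillary registers and controlled operations. Other approaches start from product formulas and then take linear combinations, either of the operators \cite{LKW} or of measured quantities \cite{RWW,WatsonWatkins}. This left open whether the gap in precision is intrinsic to products of exponentials. Theorem~\ref{thm:main} shows that it is not.

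We phrase our constructions in terms of the \newword{James reduced product} $JX$ of a pointed space $X$ \cite{James}, the monoid of words in the points of $X$ in which the base point may be inserted or deleted at will. O.~Pechenik--M.~Satriano \cite{PS} made $JX$ into an algebro-geometric object, whose regular functions are generalized quasisymmetric functions. A composition of steps $S_1(x)^{\pm1}$ is a point of $JX$ when $X$ is a wedge of two lines; the base point is the step of size $0$, and the quasisymmetric functions measure the error. The proof of Theorem~\ref{thm:main} has two steps, which can be described in this language. First, we find a short word on which all of the relevant functions of low degree vanish, and in which the base point occurs exactly once. This yields a Richardson extrapolation that uses only products and inverses (Corollary~\ref{cor:extrapolation}). Second, we slide a word slowly out of the base point, which produces a fractional power of a step (Proposition~\ref{prop:fractional}).

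Viewing words as points of a variety gives a second theorem, in which the order conditions hold exactly.

\begin{theorem}\label{thm:order}
For all $m,k\geq1$, there is a product formula of order $k$ and length at most $mk^{3+\log_2k}$.
\end{theorem}

All earlier constructions that we know of have length exponential in $k$, as does the number of order conditions. We do not know whether a length polynomial in $k$ is possible, nor the best exponent of $L$ in Theorem~\ref{thm:main}. Our constants are large, and we make no claim of practical efficiency.

Several of the ingredients have precedents. Order conditions for compositions were written as nested sums by A.~Murua--J.~M.~Sanz-Serna \cite{MSS}, and quasisymmetric functions of signed alphabets appear in \cite{AFNT}. The work closest to our proof of Theorem~\ref{thm:main} is that of Rendon--Watkins--Wiebe \cite{RWW}, who interpolate in the step size at Chebyshev nodes, though linearly and on measured data. The mechanism behind Lemma~\ref{lem:loop} is that of Uhrig's dynamical decoupling \cite{Uhrig,YangLiu}. The proof of Proposition~\ref{prop:fractional} combines Birkhoff's periodic connection matrix \cite{Birkhoff} with the usual analysis of the trapezoidal rule \cite{TW} and a double exponential cutoff \cite{TM}. Finally, composing a method that already has high order is known to reduce the number of order conditions \cite{McLachlan}, and a recursion like ours for Theorem~\ref{thm:order} was used by M.~Dud\'ik--L.~Schulman \cite{DS} to construct binary words with equal subsequence counts.

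\medskip
{\bf The remaining sections are as follows.} Section~\ref{sec:james} sets up the dictionary with the James reduced product, proves Theorem~\ref{thm:order}, and establishes the extrapolation identity. Section~\ref{sec:fractional} constructs fractional powers. Section~\ref{sec:polylog} combines these to prove Theorem~\ref{thm:main} and closes with a lower bound.

\section{Product formulas as points of a James reduced product}\label{sec:james}

The arguments of this section are algebraic. In Subsection~\ref{subsec:words}, we express the Taylor coefficients of a composition as regular functions on a James reduced product. In Subsection~\ref{subsec:order}, we use a small set of these functions to double the order of a formula. In Subsection~\ref{subsec:extrapolation}, we find a short word on which all of the coefficients of low degree vanish.

\subsection{Quasisymmetric functions of signed words}\label{subsec:words}

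Let $R$ be an algebra with augmentation ideal $I$. Following \cite[Section~2]{PS}, let $\QSym_{n,I}(R)$ be the subalgebra of $R^{\otimes n}$ generated by the sums
\begin{equation}\label{eq:qsym}
\sum_{1\leq k_1<\dots<k_r\leq n}f_1^{(k_1)}\cdots f_r^{(k_r)}\qquad(f_1,\dots,f_r\in I),
\end{equation}
where $f^{(k)}$ denotes $f$ placed in the $k$th tensor factor. This is the coordinate ring of the scheme of words of length at most $n$ on $\Spec R$. The sums \eqref{eq:qsym} do not change when a base point is inserted, so they define functions on words of every length. We need a single case of this construction.

\begin{notation}\label{not:words}
Let $R=\R[\xi_+,\xi_-]/(\xi_+\xi_-)$, let $I=(\xi_+,\xi_-)$, and let $X$ be the set of real points of $\Spec R$. Its elements are the \newword{letters} $x^+=(x,0)$ and $x^-=(0,x)$ for $x\in\R$, and its base point is $0^+=0^-$. A \newword{word} is an element $w=x_1^{e_1}\cdots x_n^{e_n}$ of $JX$, where $e_i=\pm$. We write $|w|$ for the number of its letters other than the base point. For $c\in\R$, we obtain $c\cdot w$ by multiplying every $x_i$ by $c$. We obtain $\overline w$ by reversing $w$ and changing every $e_i$.

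Let $\cB$ be an associative $\R$-algebra and let $\gamma(z)=1+\gamma_1z+\gamma_2z^2+\cdots\in\cB[[z]]$. Put
\[
\gamma[w](s)\coloneqq\gamma(x_1s)^{e_1}\cdots\gamma(x_ns)^{e_n},
\]
where the exponents are read as $\pm1$. This is well defined on $JX$ because $\gamma(0)=1$. If $\gamma$ is a function, we abbreviate $\gamma[w](1)$ to $\gamma[w]$.
\end{notation}

Words can be substituted into one another. Let $v\circ w$ be obtained from $v$ by replacing each letter $x^+$ with $x\cdot w$ and each letter $x^-$ with $\overline{x\cdot w}$. If $S(z)=\gamma[w](z)$, then
\begin{equation}\label{eq:substitution}
S[v](s)=\gamma[v\circ w](s)\qquad\text{and}\qquad|v\circ w|\leq|v|\,|w|.
\end{equation}
Note also that $S_1[w]$ is a product formula of length at most $m|w|$.

For a composition $\alpha=(a_1,\dots,a_\ell)$, write $|\alpha|=\sum a_i$ and $\gamma_\alpha=\gamma_{a_1}\cdots\gamma_{a_\ell}$.

\begin{lemma}\label{lem:dictionary}
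There are functions $M_\alpha$ on $JX$, each a linear combination of the sums \eqref{eq:qsym}, such that
\[
\gamma[w](s)=\sum_\alpha M_\alpha(w)\,\gamma_\alpha\,s^{|\alpha|}
\]
for all $\cB$, $\gamma$ and $w$.
\end{lemma}

\begin{proof}
The contribution of one letter is $\gamma(\xi_+s)\gamma(\xi_-s)^{-1}=1+\sum_{\beta\neq\varnothing}f_\beta\gamma_\beta s^{|\beta|}$. Since $\xi_+\xi_-=0$, we have $f_{(a)}=\xi_+^a-\xi_-^a$, and $f_\beta=(-1)^\ell\xi_-^{|\beta|}$ if $\beta$ has $\ell\geq2$ parts. In particular, $f_\beta\in I$. Multiplying over the letters gives the lemma with
\[
M_\alpha=\sum_{\alpha=\beta_1\cdots\beta_r}\ \sum_{k_1<\dots<k_r}f_{\beta_1}^{(k_1)}\cdots f_{\beta_r}^{(k_r)},
\]
where the outer sum is over the ways of cutting $\alpha$ into nonempty consecutive pieces.
\end{proof}

On words with only positive letters, $M_\alpha$ is the usual monomial quasisymmetric function. We call $\gamma$ \newword{universal} if the $\gamma_a$ freely generate $\cB$. In that case, the series $\gamma[w]$ determines all of the $M_\alpha(w)$.

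\begin{definition}\label{def:order}
A word $w$ has \newword{order} $k$ if, for $|\alpha|\leq k$, we have $M_\alpha(w)=1/|\alpha|!$ when every part of $\alpha$ is $1$, and $M_\alpha(w)=0$ otherwise.
\end{definition}

By Lemma~\ref{lem:dictionary}, it is equivalent to ask that $\gamma[w](s)=e^{s\gamma_1}+O(s^{k+1})$ for the universal $\gamma$, or for every $\gamma$. So if $w$ has order $k$, then so does the product formula $S_1[w]$.

\begin{example}\label{ex:strang}
The word $1^+$ has order $1$. For $w=(\tfrac12)^+(-\tfrac12)^-$, we find $M_{(1)}=1$, $M_{(2)}=0$ and $M_{(1,1)}=\tfrac12$, so $w$ has order $2$. The corresponding formula is the Strang splitting $e^{A_1/2}\cdots e^{A_m/2}e^{A_m/2}\cdots e^{A_1/2}$.
\end{example}

\subsection{Words of high order}\label{subsec:order}

Definition~\ref{def:order} imposes exponentially many conditions. However, only $O(k^2)$ functions matter when we substitute a word of order $k$ and ask for order $2k+1$.

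Fix $k\geq1$, and let
\[
D=\{(a,b)\in\Z^2: a>k,\ b\geq0,\ a+b\leq2k+1\},\qquad|D|=\tfrac12(k+1)(k+2).
\]
For $v=x_1^{e_1}\cdots x_n^{e_n}$, let $\pi_i=\sum_{j\leq i}e_jx_j$. Let $t_i=\pi_{i-1}$ if $e_i=+$, and $t_i=\pi_i$ if $e_i=-$. Define quasisymmetric functions
\[
\pi(v)=\pi_n\qquad\text{and}\qquad g_{a,b}(v)=\sum_{i=1}^ne_i\,x_i^a\,t_i^b\quad\text{for }(a,b)\in D,
\]
and let $g(v)\in\R^D$ be the vector of the $g_{a,b}(v)$.

\begin{lemma}\label{lem:linear-error}
If $w$ has order $k$, and if $\pi(v)=1$ and $g(v)=0$, then $v\circ w$ has order $2k+1$.
\end{lemma}

\begin{proof}
Let $\gamma$ be universal, let $Y=\gamma_1$, and let $S(z)=\gamma[w](z)$. Write $S(z)e^{-zY}=1+\sum_{a>k}E_az^a$. For real $t$ and $x$, put
\[
U(t,x)\coloneqq e^{tsY}S(xs)e^{-(t+x)sY}=1+\sum_{a>k}\sum_{b\geq0}x^at^b\,\frac{s^{a+b}}{b!}\ad_Y^b(E_a).
\]
For either sign $e_i$, we have $e^{\pi_{i-1}sY}S(x_is)^{e_i}e^{-\pi_isY}=U(t_i,x_i)^{e_i}$. Each $U(t_i,x_i)-1$ is $O(s^{k+1})$, so a product of two such terms is $O(s^{2k+2})$. Multiplying over $i$ therefore gives
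\[
S[v](s)\,e^{-\pi(v)sY}=1+\sum_{(a,b)\in D}g_{a,b}(v)\,\frac{s^{a+b}}{b!}\ad_Y^b(E_a)+O(s^{2k+2}).
\]
The lemma now follows from \eqref{eq:substitution}.
\end{proof}

\begin{lemma}\label{lem:solve}
There is a word $v$ with $\pi(v)=1$, $g(v)=0$ and $|v|\leq5|D|+1$.
\end{lemma}

\begin{proof}
If $\pi(u)=0$, then $g(uu')=g(u)+g(u')$ for every word $u'$. Consider the words
\[
u(t,x,h)=t^+\,(x+h)^+\,h^-\,x^-\,t^-.
\]
They satisfy $\pi=0$ and
\[
g_{a,b}(u(t,x,h))=(x+h)^at^b-h^a(t+x)^b-x^at^b.
\]
This vanishes at $h=0$. Since $a\geq2$, its derivative in $h$ at $h=0$ is $ax^{a-1}t^b$. These monomials are linearly independent, so there are $|D|$ points $(t_l,x_l)\in\R^2$ at which the resulting vectors form a basis of $\R^D$. By the inverse function theorem, the image of the map
\[
\R^{|D|}\longrightarrow\R^D,\qquad(h_l)\longmapsto g\Bigl(\prod_lu(t_l,x_l,h_l)\Bigr)
\]
contains a neighborhood of $0$. Moreover, $g_{a,b}(c\cdot u)=c^{a+b}g_{a,b}(u)$. Hence every vector of $\R^D$ has the form $g(u)$ with $\pi(u)=0$ and $|u|\leq5|D|$. Choose such a $u$ with $g(u)=-g(1^+)$, and let $v=u\,1^+$.
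\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $n(k)$ be the least value of $|w|$ among words of order $k$, so that $n(1)=1$. For $k=2^j-1$ with $j\geq1$, we have $5|D|+1\leq4^{j+1}$. By Lemmas~\ref{lem:linear-error} and~\ref{lem:solve}, $n(2^{j+1}-1)\leq4^{j+1}n(2^j-1)$, and so $n(2^J-1)\leq2^{J^2+J-2}$ for all $J\geq1$. Given $k$, let $J$ be least with $2^J-1\geq k$. Then $J\leq1+\log_2k$, whence $n(k)\leq k^{3+\log_2k}$. Applying the word to $S_1$ proves the theorem.
\end{proof}

\subsection{Extrapolation to the base point}\label{subsec:extrapolation}

We next construct a word of length linear in $p$ that satisfies exponentially many equations $M_\alpha=0$. Let $\cT$ be the set of series $g(\theta)=1+\sum_{a\geq1}g_a(\theta)s^a$ in which $g_a$ is a $\cB$-valued trigonometric polynomial of degree at most $a$. This is a group under multiplication, and it is stable under translation and reflection of $\theta$.

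\begin{lemma}\label{lem:loop}
Suppose that $g\in\cT$ satisfies $g(-\theta)=g(\theta)^{-1}$. Then, for all $p\geq1$ and $\theta_0\in\R$,
\[
g(\theta_0)\,g\bigl(\theta_0+\tfrac{2\pi}p\bigr)\cdots g\bigl(\theta_0+\tfrac{2\pi(p-1)}p\bigr)=1+O(s^p).
\]
\end{lemma}

\begin{proof}
Let $\omega=\pi/p$. We show by induction on $a=1,\dots,p$ that there is an $h\in\cT$, even in $\theta$, for which
\[
r(\theta)\coloneqq h(\theta-\omega)\,g(\theta)\,h(\theta+\omega)^{-1}=1+O(s^a).
\]
For $a=1$, take $h=1$. Suppose that we have $h$ for some $a<p$. Since $h$ is even,
\[
r(-\theta)=h(\theta+\omega)\,g(\theta)^{-1}\,h(\theta-\omega)^{-1}=r(\theta)^{-1}.
\]
Thus the coefficient $r_a$ of $s^a$ in $r$ is odd, say $r_a=\sum_{l=1}^ab_l\sin l\theta$. As $\sin l\omega\neq0$ for $1\leq l<p$, we may put
\[
\nu(\theta)=-\sum_{l=1}^a\frac{b_l\cos l\theta}{2\sin l\omega}.
\]
Then $\nu(\theta-\omega)-\nu(\theta+\omega)=-r_a(\theta)$, so replacing $h$ by $(1+\nu s^a)h$ completes the inductive step.

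For $a=p$, we obtain $g(\theta)=h(\theta-\omega)^{-1}h(\theta+\omega)+O(s^p)$. The product in the statement now telescopes to $h(\theta_0-\omega)^{-1}h(\theta_0-\omega+2\pi)=1$ modulo $s^p$.
\end{proof}

\begin{theorem}\label{thm:chebyshev}
Let $p\geq3$ be odd, let $x_n=\sin\frac{\pi n}{2p}$, and let
\[
w=x_0^-\,x_1^+\,x_4^-\,x_5^+\cdots x_{4p-4}^-\,x_{4p-3}^+.
\]
Then $M_\alpha(w)=0$ whenever $0<|\alpha|<p$. Of the $2p$ letters displayed, only the first is the base point. The others satisfy
\begin{equation}\label{eq:node-sum}
\sum\frac1{|x_n|}\leq4p(1+\log p).
\end{equation}
\end{theorem}

\begin{proof}
Let $\gamma$ be universal and let $\psi=\pi/(4p)$. The series
\[
g(\theta)=\gamma\bigl(-s\cos(\theta-\psi)\bigr)^{-1}\,\gamma\bigl(-s\cos(\theta+\psi)\bigr)
\]
lies in $\cT$ and satisfies $g(-\theta)=g(\theta)^{-1}$. For $\theta_0=\pi/2+\psi$, we have $g(\theta_0+2\pi j/p)=\gamma(x_{4j}s)^{-1}\gamma(x_{4j+1}s)$. Lemma~\ref{lem:loop} gives $\gamma[w](s)=1+O(s^p)$, which is the first assertion.

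For $0<n<4p$, we have $x_n=0$ only when $n=2p$. This index does not occur in $w$, because $2p\equiv2\pmod4$. Finally, if $d$ is the distance from $n$ to $2p\Z$, then $|x_n|\geq d/p$. Each $d\in\{1,\dots,p\}$ arises at most four times, which gives \eqref{eq:node-sum}.
\end{proof}

Since the base point occurs only once, we can solve for the value of a function there. From now on, $\cB$ is a complex Banach algebra with $\|1\|=1$.

\begin{corollary}[{Multiplicative extrapolation}]\label{cor:extrapolation}
Let $\gamma$ be a holomorphic function on the disc $|z|\leq r$, with values in the invertible elements of $\cB$, such that $\|\gamma(z)^{\pm1}\|\leq B$. With $p$ and $x_n$ as in Theorem~\ref{thm:chebyshev}, put
\[
W(s)=\gamma(x_1s)\,\gamma(x_4s)^{-1}\gamma(x_5s)\cdots\gamma(x_{4p-4}s)^{-1}\gamma(x_{4p-3}s).
\]
Then $\|W(s)-\gamma(0)\|\leq2\,(B^2|s|/r)^p$ for $|s|\leq r$.
\end{corollary}

\begin{proof}
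Apply Theorem~\ref{thm:chebyshev} to the series $\beta(z)=\gamma(0)^{-1}\gamma(z)$. We have $\beta(z)^{-1}\beta(z')=\gamma(z)^{-1}\gamma(z')$, so
\[
\gamma(0)^{-1}W(s)=\beta[w](s)=1+O(s^p).
\]
Thus $W-\gamma(0)$ vanishes to order $p$ at $0$. Since $B\geq1$, its norm on the disc is at most $2B^{2p}$. The Schwarz lemma gives the result.
\end{proof}

\begin{example}\label{ex:p3}
For $p=3$, the corollary says that
\[
\gamma(\tfrac12s)\,\gamma(\tfrac{\sqrt3}2s)^{-1}\,\gamma(\tfrac12s)\,\gamma(-\tfrac{\sqrt3}2s)^{-1}\,\gamma(-s)=\gamma(0)+O(s^3).
\]
For scalar $\gamma$, taking logarithms turns this into a Richardson extrapolation with weights $\pm1$. Indeed, $\tfrac12-\tfrac{\sqrt3}2+\tfrac12+\tfrac{\sqrt3}2-1=0$ and $\tfrac14-\tfrac34+\tfrac14-\tfrac34+1=0$. Theorem~\ref{thm:chebyshev} says that, with the letters in this order, the commutator terms cancel as well, for every odd $p$.
\end{example}

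\section{Fractional powers from words leaving the base point}\label{sec:fractional}

We would like to apply Corollary~\ref{cor:extrapolation} to $\gamma(z)=S_1(z)^{T/z}$, whose value at $0$ is $e^{TA}$. The obstacle is that $T/z$ is not an integer at the nodes. In this section, we show that fractional powers are themselves well approximated by short words.

Consider a word whose letters rise slowly from the base point to $1^+$. Advancing every letter by one position amounts to appending a letter $1^+$, because letters at the base point are deleted. We will see that advancing by a fraction $\lambda$ of a position has the effect of appending the $\lambda$th power of that letter. The rise is governed by the following function.

\begin{lemma}\label{lem:switch}
For $y>0$, the function
\[
\sigma(\zeta)=\frac1{1+\exp(-\sinh(\zeta/2y))}
\]
is holomorphic on the strip $|\im\zeta|\leq y$. There it satisfies $|\sigma(\zeta)|\leq2$ and, when $\re\zeta\geq0$,
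\[
|\sigma(-\zeta)|=|1-\sigma(\zeta)|\leq2\exp\Bigl(-\tfrac12\sinh\frac{\re\zeta}{2y}\Bigr).
\]
\end{lemma}

\begin{proof}
As $\sigma(-\zeta)=1-\sigma(\zeta)$, we may assume $\zeta/2y=a+ib$ with $a\geq0$ and $|b|\leq\frac12$. Then $\chi=\sinh(a+ib)$ has $\re\chi\geq\frac12\sinh a$ and $|\im\chi|\leq\frac12\cosh a$. If $\cosh a\leq3$, then $|\im\chi|<\pi/2$, and so $\re e^{-\chi}>0$. Otherwise, $\re\chi>1$, and so $|e^{-\chi}|<\frac12$. In both cases, $|1+e^{-\chi}|\geq\frac12$. The bounds follow, since $1-\sigma=e^{-\chi}/(1+e^{-\chi})$.
\end{proof}

For $y\geq3$ and $\lambda\in[0,1]$, let $M=\lceil6y\log y\rceil$, and define words
\begin{equation}\label{eq:fractional-word}
u_\lambda=\sigma(\lambda-M)^+\,\sigma(\lambda-M+1)^+\cdots\sigma(\lambda+M)^+\qquad\text{and}\qquad v_\lambda=\overline{u_0}\,u_\lambda.
\end{equation}
Their letters lie in $[0,1]$, and $|v_\lambda|\leq4M+2\leq30y\log y$. Below, $\log$ of an element near $1$ is defined by the usual power series, and $G^\lambda=\exp(\lambda\log G)$.

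\begin{proposition}[{Fractional powers}]\label{prop:fractional}
There is an absolute constant $y_0\geq3$ with the following property. Let $y\geq y_0$, and let $F$ be a holomorphic $\cB$-valued function on $|z|\leq3$ with
\[
F(0)=1\qquad\text{and}\qquad\|F(z)-1\|\leq\eta\coloneqq\frac1{40\log y}.
\]
Then $\|F[v_\lambda]-F(1)^\lambda\|\leq e^{-y}$ for all $\lambda\in[0,1]$.
\end{proposition}

\begin{proof}
Throughout, we take $y$ larger than a suitable absolute constant. Let $Z=\log F(1)$. We have $\|Z\|\leq2\eta$ and $\|F(z)^{\pm1}\|\leq e^{2\eta}$. By Cauchy's estimate, $\|F'(z)\|\leq\eta$ for $|z|\leq2$. Note also that $8\eta\leq1$ and $8\eta M\leq2y$.

Let $\Omega$ be the rectangle $|\re\zeta|\leq2$, $|\im\zeta|\leq y$. For $\zeta\in\Omega$ and $n\geq M$, put
\[
P_n(\zeta)=F(\sigma(\zeta-n))\,F(\sigma(\zeta-n+1))\cdots F(\sigma(\zeta+n))\qquad\text{and}\qquad K_n(\zeta)=P_n(\zeta)\,e^{-(\zeta+n)Z}.
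\]
Since $|\zeta|+1\leq n$, we have
\begin{equation}\label{eq:crude}
\|P_n(\zeta)\|\,\|e^{-(\zeta+n)Z}\|\leq e^{2\eta(3n+1+|\zeta|)}\leq e^{8\eta n}.
\end{equation}

We first show that the $K_n$ converge. We have $\frac12\sinh\frac{n-2}{2y}\geq3n+1$ for all $n\geq6y\log y$. Indeed, at $n=6y\log y$ the left side is asymptotic to $y^3/4$, and beyond that point its derivative exceeds $3$. By Lemma~\ref{lem:switch}, it follows that
\begin{equation}\label{eq:tails}
|\sigma(\zeta-n)|\leq e^{-3n}\qquad\text{and}\qquad|1-\sigma(\zeta+n)|\leq e^{-3n}
\end{equation}
for $\zeta\in\Omega$ and $n\geq M$. Now
\[
K_{n+1}-K_n=(UP_nV-P_n)\,e^{-(\zeta+n)Z},
\]
where $U=F(\sigma(\zeta-n-1))$ and $V=F(\sigma(\zeta+n+1))F(1)^{-1}$. By \eqref{eq:tails}, both $U$ and $V$ are within $e^{-3n}$ of $1$. Hence \eqref{eq:crude} gives $\|K_{n+1}-K_n\|\leq3e^{-3n}e^{8\eta n}\leq3e^{-2n}$. So the $K_n$ converge uniformly on $\Omega$ to a function $K$, continuous on $\Omega$ and holomorphic in its interior, with
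\begin{equation}\label{eq:limit}
\|K-K_M\|\leq4e^{-2M}\leq e^{-4y}\qquad\text{and}\qquad\|K\|\leq2e^{2y}.
\end{equation}

Next, we show that $K$ is nearly constant on the real axis. When $\zeta$ and $\zeta+1$ lie in $\Omega$, we have
\[
K_{n+1}(\zeta)=F(\sigma(\zeta-n-1))\,F(\sigma(\zeta-n))\,K_n(\zeta+1).
\]
The first two factors tend to $F(0)=1$, so $K(\zeta)=K(\zeta+1)$. Thus $K$ extends to a function of period $1$ on the strip $|\im\zeta|\leq y$. Moving the path of integration to an edge of the strip, we see that its $l$th Fourier coefficient has norm at most $2e^{2y}e^{-2\pi|l|y}$. Therefore
\[
\|K(\lambda)-K(0)\|\leq8e^{2y}\sum_{l\geq1}e^{-2\pi ly}\leq9e^{-4y}.
\]
With \eqref{eq:limit}, this gives $\|K_M(\lambda)-K_M(0)\|\leq11e^{-4y}$.

Finally, $F[v_\lambda]=P_M(0)^{-1}P_M(\lambda)$, and so
\[
F[v_\lambda]-e^{\lambda Z}=P_M(0)^{-1}\bigl(K_M(\lambda)-K_M(0)\bigr)e^{(\lambda+M)Z}.
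\]
The norms of the two outer factors have product at most $e^{2\eta(3M+2)}\leq e^{2y}$. Hence the left side has norm at most $11e^{-2y}\leq e^{-y}$.
\end{proof}

\section{Product formulas of polylogarithmic length}\label{sec:polylog}

We now combine extrapolation with fractional powers. We work with the following data.

\begin{notation}\label{not:base}
Let $A_1,\dots,A_m\in\cB$ satisfy $\sum_i\|A_i\|\leq1$, and let $A$ be their sum. Fix $q\geq1$ and a word $w_q$ of order $q$, for instance one from Subsection~\ref{subsec:order}. Let $\kappa$ be the sum of the absolute values of its letters. Then $\kappa\geq M_{(1)}(w_q)=1$, and both $\kappa$ and $|w_q|$ depend only on $q$. Put
\[
S(z)=S_1[w_q](z)\qquad\text{and}\qquad\Gamma(z)=z^{-1}\log S(z).
\]
\end{notation}

For $|z|\leq1/(4\kappa)$, comparing power series gives
\begin{equation}\label{eq:base-bounds}
\|S(z)-1\|\leq e^{\kappa|z|}-1\leq2\kappa|z|\leq\tfrac12,\qquad\text{and hence}\qquad\|\Gamma(z)\|\leq4\kappa.
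\end{equation}
In particular, $\Gamma$ is holomorphic on this disc. Since $w_q$ has order $q$, the function $\Gamma-A$ vanishes to order $q$ at $0$. By the Schwarz lemma,
\begin{equation}\label{eq:gamma-close}
\|\Gamma(z)-A\|\leq5\kappa\,(4\kappa|z|)^q.
\end{equation}

\begin{definition}\label{def:block}
Let $T>0$, let $0<r\leq1/(4\kappa)$, and let $p\geq3$ be odd. Put
\[
y=y_0+12p\qquad\text{and}\qquad s=\frac r{e^9\log y}.
\]
For each of the $2p-1$ letters $x^e$ of the word in Theorem~\ref{thm:chebyshev} other than the base point, let $c=xs$, and write
\[
\frac{eT}c=n+\lambda\qquad\text{with }n\in\Z\text{ and }0\leq\lambda<1,
\]
where the sign $e$ is read as $\pm1$. Replace the letter by $|n|$ copies of $c^+$ or $c^-$, according to the sign of $n$, followed by the word $c\cdot v_\lambda$ of \eqref{eq:fractional-word}. We denote the resulting word by $b(T,r,p)$.
\end{definition}

The word $b(T,r,p)$ does not depend on the $A_i$. The following is the precise form of our main result.

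\begin{theorem}\label{thm:block}
The word $b=b(T,r,p)$ satisfies
\begin{equation}\label{eq:block-length}
|b|=O\bigl(Tr^{-1}p\log^2p+p^2\log p\bigr),
\end{equation}
with an absolute implied constant. If $\|\exp(\pm T\Gamma(z))\|\leq e^4$ for all $|z|\leq r$, then
\[
\|S[b]-e^{TA}\|\leq3e^{-p}.
\]
\end{theorem}

\begin{proof}
The letter $x^\pm$ is replaced by at most $T/(s|x|)+1+30y\log y$ letters. Summing and using \eqref{eq:node-sum} gives \eqref{eq:block-length}.

Let $\gamma(z)=\exp(T\Gamma(z))$, so that $\gamma(0)=e^{TA}$. We apply Corollary~\ref{cor:extrapolation} with $B=e^4$. Since $B^2s/r\leq e^{-1}$, we obtain
\begin{equation}\label{eq:outer-error}
\|W(s)-e^{TA}\|\leq2e^{-p}.
\end{equation}
In the notation of Definition~\ref{def:block}, each of the $2p-1$ factors of $W(s)$ has the form
\[
G=\gamma(c)^{\pm1}=S(c)^{n}S(c)^\lambda.
\]
The corresponding factor of $S[b]$ is $G'=S(c)^nF[v_\lambda]$, where $F(z)=S(cz)$.

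For $|z|\leq3$, we have $\|F(z)-1\|\leq6\kappa s\leq1/(40\log y)$ by \eqref{eq:base-bounds}. So Proposition~\ref{prop:fractional} applies to $F$. Moreover,
\[
\|S(c)^n\|=\|GS(c)^{-\lambda}\|\leq e^4e^{4\kappa|c|}\leq e^5.
\]
Therefore $\|G'-G\|\leq e^{5-y}$, and both $G$ and $G'$ have norm at most $e^5$. Replacing the factors one at a time, we find
\[
\|S[b]-W(s)\|\leq2p\,e^{10p-y}\leq2p\,e^{-2p}\leq e^{-p}.
\]
Together with \eqref{eq:outer-error}, this proves the theorem.
\end{proof}

For time $1$, the hypothesis of Theorem~\ref{thm:block} holds without any assumption of adjointness.

\begin{corollary}\label{cor:banach}
Let $0<\eps<1$ and $L=\log(4/\eps)$. There is a product formula of length $O(mL^2\log L)$ that is within $\eps$ of $e^A$ whenever $A_1,\dots,A_m$ lie in a Banach algebra and $\sum_i\|A_i\|\leq1$.
\end{corollary}

\begin{proof}
Take $q=1$ and $w_q=1^+$, so that $\kappa=1$ and $S=S_1$. By \eqref{eq:base-bounds}, Theorem~\ref{thm:block} applies with $T=1$ and $r=\frac14$. Let $p$ be the least odd integer with $p\geq L+2$.
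\end{proof}

For skew-adjoint operators, one word can cover a much longer time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $q\geq2/\delta$. Note that $L>1$. Let $p$ be the least odd integer with $p\geq L+2$, and put
\[
\ell=\lceil\tau/L\rceil,\qquad T=\tau/\ell\leq L,\qquad r=\frac{(5\kappa L)^{-1/q}}{4\kappa}.
\]
By \eqref{eq:gamma-close}, we have $T\|\Gamma(z)-A\|\leq1$ for $|z|\leq r$. Since $e^{tA}$ is unitary for real $t$, the Lie--Trotter limit shows that $\|e^{\pm T(A+E)}\|\leq e^{T\|E\|}$ for every bounded $E$. Taking $E=\Gamma(z)-A$, we see that the hypothesis of Theorem~\ref{thm:block} holds. So for $b=b(T,r,p)$,
\[
\|S[b]-e^{TA}\|\leq3e^{-p}\leq e^{-L}.
\]
Both $S[b]$ and $e^{TA}$ are unitary, and hence
\[
\|S[b]^\ell-e^{\tau A}\|\leq\ell e^{-L}\leq(\tau+1)e^{-L}\leq\eps.
\]
By \eqref{eq:substitution}, $S[b]^\ell$ is a product formula of length at most $m\,|w_q|\,|b|\,\ell$. Here $\ell\leq(\tau+L)/L$, while \eqref{eq:block-length} gives
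\[
|b|=O\bigl(L^{2+1/q}\log^2(L+2)\bigr)=O(L^{2+\delta}),
\]
with constants depending only on $q$. This is the required bound.
\end{proof}

\begin{remark}\label{rmk:standard-tools}
The standard tools do not seem to give Theorem~\ref{thm:main}. Solving the order conditions by a count of parameters requires exponentially many letters, and Theorem~\ref{thm:order} still falls short of a polynomial bound. The Solovay--Kitaev algorithm \cite{DawsonNielsen} does give polylogarithmic length, but its output depends on the operators and its constants depend on the dimension. Our words avoid the count of parameters because they satisfy exponentially many conditions for a structural reason: a telescoping product in Lemma~\ref{lem:loop}, and periodicity in Proposition~\ref{prop:fractional}.

Like every real formula of order greater than $2$ for two or more operators \cite{Sheng,Suzuki91}, ours involve negative $t_j$.
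\end{remark}

We finish with the light-cone example that underlies the lower bound of \cite{BCCKS14}. It shows that, for $\tau=1$, the optimal exponent of $\log(1/\eps)$ lies between $1$ and $2$.

\begin{example}\label{ex:lower}
Consider any product formula of length $N\geq1$, with $m=2$. On $\C^{N+2}$, with matrix units $E_{ij}$ for $0\leq i,j\leq N+1$, let
\[
A_1=\tfrac12\sum_{j\text{ even}}(E_{j+1,j}-E_{j,j+1})\qquad\text{and}\qquad A_2=\tfrac12\sum_{j\text{ odd}}(E_{j+1,j}-E_{j,j+1}),
\]
where $0\leq j\leq N$. These are skew-adjoint of norm $\frac12$. Every $e^{tA_i}$ is tridiagonal, so the $(N+1,0)$ entry of the formula is $0$.

The same entry of $e^A$ is a sum over walks from $0$ to $N+1$. The direct walk contributes $\mu=2^{-N-1}/(N+1)!$. The walks with $d\geq1$ backward steps contribute at most
\[
\frac{2^{-N-1-2d}}{d!\,(N+1+d)!}\leq\frac\mu{8^d\,d!}
\]
in absolute value, and these bounds sum to less than $\mu/2$. The error of the formula is thus at least $2^{-N-2}/(N+1)!$. Consequently, error $\eps$ requires $N=\Omega(\log(1/\eps)/\log\log(1/\eps))$ as $\eps\to0$.
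\end{example}

\end{document}
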